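\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\tr}{tr}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Dirichlet Series of Non-arithmetic Hecke Groups]{Zeros of Dirichlet Series Attached to Non-arithmetic Hecke Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet series of a cusp form with real coefficients on a non-arithmetic Hecke triangle group has a positive proportion of its zeros on the critical line. This improves the classical lower bound of order $T$ to the correct order $T\log T$. We also determine the order of every positive moment up to the second, and show that the Riemann Hypothesis fails for each of these series. The results are unconditional and hold in every weight.
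\end{abstract}

\maketitle

\section{Introduction}
A basic question about a Dirichlet series with a functional equation is how many of its zeros lie on the line of symmetry. For the Riemann zeta function, Hardy and Littlewood \cite{HL} found $\gg T$ such zeros up to height $T$. Selberg \cite{Selberg} improved this to $\gg T\log T$, a positive proportion of all the zeros. Hafner \cite{Hafner} proved the same for Hecke eigenforms on the modular group. For linear combinations of Euler products, see the conditional work of Bombieri and Hejhal \cite{BH} and the unconditional work of Rezvyakova \cite{Rez}, which develops a method of Selberg. All these positive-proportion results depend on Euler products.

In this article we study a classical family for which no Euler products are available. Let $q\ge3$ be an integer, $\lambda=2\cos(\pi/q)$, $k>0$ and $\epsilon=\pm1$. Let
\[
f(z)=\sum_{n\ge1}a(n)n^{(k-1)/2}e^{2\pi inz}
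\]
be a nonzero holomorphic function on the upper half-plane $\HH$ such that
\begin{equation}\label{eq:modular}
f\left(-\frac1{\lambda^2z}\right)=\epsilon\left(\frac{\lambda z}{i}\right)^kf(z).
\end{equation}
Thus $f$ is a cusp form for the Hecke triangle group $\Gamma$, which is generated by $z\mapsto z+1$ and $z\mapsto-1/(\lambda^2z)$ and has signature $(2,q,\infty)$. Such forms exist for every $q$, for example in weight $4q/(q-2)$, and each space of them has a basis with real coefficients. The series $L(s)=\sum a(n)n^{-s}$ extends to an entire function, and
\[
\Lambda(s):=\left(\frac{\lambda}{2\pi}\right)^s\Gamma\left(s+\frac{k-1}2\right)L(s)=\epsilon\Lambda(1-s).
\]
Hecke \cite{Hecke1} arrived at these series when he solved this functional equation for $0<\lambda<2$. The group $\Gamma$ is arithmetic only for $q=3,4,6$. \emph{We assume throughout that $q\notin\{3,4,6\}$.}

In 1937 Hecke \cite{Hecke2} asked how far the theorems on the zeros of $\zeta(s)$ extend to his series, and he proved analogues of Hardy's theorem. The number of nontrivial zeros of $L(s)$ with ordinate in $(0,T]$ is
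\[
N(T)=\frac T\pi\log T+O(T);
\]
see \cite{Lek,Berndt}. Let $N_0(T)$ count the distinct zeros of odd order among them which lie on $\Re s=1/2$. For real coefficients, the method of Hardy and Littlewood, developed in this setting by Lekkerkerker \cite{Lek}, gives $N_0(T)\gg T$. More recent work on the critical zeros of solutions of Hecke's functional equation can be found in \cite{Ribeiro}. We know of no earlier bound of larger order than $T$ for any cusp form on a non-arithmetic group. Our main theorem gives the correct order.

\begin{thm}\label{thm:main}
Suppose that the coefficients $a(n)$ are real. Then, for all sufficiently large $T$,
\[
N_0(T)\gg_f T\log T.
\]
In particular, a positive proportion of the zeros of $L(s)$ lie on the critical line.
\end{thm}

The proof contains a compactness argument, and we do not obtain a numerical proportion.

\subsection{Low moments on the critical line}
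For an Euler product, the second moment is expected to come from a sparse set of large values, and Selberg's mollifier serves to damp these values. Our series behave differently, and no mollifier is needed.

\begin{thm}\label{thm:first}
For all sufficiently large $T$,
\[
\int_T^{2T}|L(\tfrac12+it)|\,dt\gg_f T(\log T)^{1/2}.
\]
\end{thm}

This determines the low moments. The exponent $\kappa$ below should be compared with the exponent $\kappa^2$ expected for a Hecke eigenform.

\begin{cor}
For fixed $0<\kappa\le1$ and all sufficiently large $T$,
\[
\int_T^{2T}|L(\tfrac12+it)|^{2\kappa}\,dt\asymp_{f,\kappa}T(\log T)^{\kappa}.
\]
\end{cor}
\begin{proof}
The second moment is $O(T\log T)$ by Lemma~\ref{lem:second}, so the upper bound follows from H\"older's inequality. By Theorem~\ref{thm:first} and the Cauchy--Schwarz inequality, $|L(\frac12+it)|\gg(\log T)^{1/2}$ on a subset of $[T,2T]$ of measure $\gg T$. This gives the lower bound.
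\end{proof}

\subsection{Zeros off the critical line}
Davenport and Heilbronn \cite{DH} showed that a functional equation does not force the Riemann Hypothesis. For modular forms on congruence groups, zeros off the line were found by Conrey and Ghosh \cite{CG} and by Booker and Thorne \cite{BT}. Those series are again combinations of Euler products. We prove the following non-arithmetic counterpart.

\begin{thm}\label{thm:off}
There is $\sigma_0=\sigma_0(f)>1/2$ such that, for all sufficiently large $T$, the function $L(s)$ has $\gg_fT$ zeros with $\Re s>\sigma_0$ and $0<\Im s\le T$.
\end{thm}

\subsection*{Overview of the proof}
All three theorems follow from Proposition~\ref{prop:orth}. It says that the sequences $n\mapsto a(mn)$ and $n\mapsto a(m'n)$ are orthogonal for $m\ne m'$, with a power saving and with polynomial dependence on $m$ and $m'$. To deduce Theorem~\ref{thm:first} we condition on the small primes, as Harper \cite{Harper} does for random multiplicative functions. Here orthogonality makes the conditional variance uniformly $O(\log T)$. Theorem~\ref{thm:main} then follows from the sign-change argument of Hardy and Littlewood.

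Orthogonality is a statement about pairs of long horocycles. Its qualitative form belongs to Ratner's theory of joinings \cite{Ratner}, which was applied to dilated sequences by Bourgain, Sarnak and Ziegler \cite{BSZ}. The polynomially effective theorems of Lindenstrauss and Mohammadi \cite{LM} and of Lindenstrauss, Mohammadi and Wang \cite{LMW} on individual orbits assume an arithmetic lattice, so we prove the estimate that we need directly. As in those papers, we first produce many separated pieces of orbit and then let them spread apart. We finish with Ratner's shearing argument.

The first step requires the groups $\Gamma\cap g^{-1}\Gamma g$ to be uniformly small for rational $g\notin\Gamma$. Gaps of this kind were proved by Solan \cite{Solan1,Solan2}, by ergodic methods, for orbit stabilisers in quotients of $\mathrm{SL}_2(\mathbb C)$ and in strata of translation surfaces. We obtain ours from a subharmonic function built out of the modular embedding of Cohen and Wolfart \cite{CW}.

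\section{Preliminary tools}
The letters $A$ and $c$ denote large and small positive constants which may change from one occurrence to the next. They, and all implied constants, may depend on $f$. Since $(\Im z)^{k/2}|f(z)|$ is $\Gamma$-invariant and decays exponentially in the cusp, it is bounded. Parseval's identity therefore gives
\begin{equation}\label{eq:hecke}
\sum_{n\le x}|a(n)|^2\ll x.
\end{equation}

\subsection{Horocycles and correlations}
Let $G=\mathrm{PSL}_2(\mathbb R)$ and $X=\Gamma\backslash G$, with Haar measure normalised so that $X$ has volume one. We identify a real matrix of positive determinant with the corresponding element of $G$. The Euclidean norm of a matrix is $\|\cdot\|$, and for elements of $G$ we use representatives of determinant one. Let $B(r)$ be the set of $h\in G$ having a representative with $\|h-I\|\le r$. For $r\le1$ this set is symmetric, has measure $\asymp r^3$, and satisfies $B(r)B(r)\subset B(3r)$. We write $d$ for the hyperbolic distance and $\DD(z,r)$ for a hyperbolic disc.

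Put $\hgt(z)=\max(1,\max_{\gamma\in\Gamma}\Im\gamma z)$ and $\hgt(\Gamma b)=\hgt(b\cdot i)$. The function $\log\hgt$ is $1$-Lipschitz on $\HH$, and $\{\hgt>1\}$ is a disjoint union of horoballs. There is $0<c_0<1$ such that
\begin{equation}\label{eq:inj}
b^{-1}\Gamma b\cap B\big(3c_0/\hgt(\Gamma b)\big)=\{1\}\qquad(b\in G).
\end{equation}
In particular $h\mapsto xh$ is injective on $B(c_0/\hgt(x))$.

Let $p(u,Y)\in G$ be the map $z\mapsto u+Yz$, so that $p(u,Y)p(u',Y')=p(u+Yu',YY')$. The following form of the equidistribution of horocycles is standard; see \cite[\S2.4]{KM} and \cite{Strom}. The $C^m$ norm is taken with respect to left-invariant vector fields.

\begin{lem}\label{lem:equi}
There is an integer $m$ such that, for $x\in X$, $0<Y\le1$ and smooth $\psi$,
\[
\int_0^1\psi(xp(u,Y))\,du=\int_X\psi+O\big(\|\psi\|_{C^m}\hgt(x)^AY^c\big).
\]
Consequently, for $V\ge2$,
\begin{equation}\label{eq:nondiv}
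\meas\{u\in[0,1]:\hgt(xp(u,Y))>V\}\ll V^{-1}+\hgt(x)^AY^c.
\end{equation}
\end{lem}
\begin{proof}
Smooth the ends of the arc $\{xp(u,1)\}$ at scale $\eta$, and thicken it smoothly by lower triangular matrices in $B(\eta)$. These matrices are not expanded by right translation by $p(0,Y)$, so the integral changes by $O(\eta\|\psi\|_{C^1})$. The thickened arc has a density on $X$ with Sobolev norms $O((\hgt(x)/\eta)^A)$. Now apply exponential mixing of the geodesic flow, and take $\eta$ to be a small power of $Y$. For \eqref{eq:nondiv}, take a smooth majorant of $\{\hgt>V\}$.
\end{proof}

We shall use Remez's inequality in the following form. If $P\ne0$ is a polynomial of degree at most four and $I$ is an interval, then
\begin{equation}\label{eq:remez}
\meas\{u\in I:|P(u)|\le\eta\sup\nolimits_I|P|\}\ll\eta^{1/4}|I|.
\end{equation}
For $h=(h_{ij})\in\mathrm{SL}_2(\mathbb R)$ put $Q_h(u)=h_{12}+(h_{11}-h_{22})u-h_{21}u^2$. Then $h(u)-u=Q_h(u)/(h_{21}u+h_{22})$. Since $(\tr h)^2=4+(h_{11}-h_{22})^2+4h_{12}h_{21}$, we have
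\begin{equation}\label{eq:Q}
\|h-I\|\ll\sup_{[0,1]}|Q_h|\qquad\text{if }\tr h>0\text{ and }\sup_{[0,1]}|Q_h|\le1.
\end{equation}

On the universal cover of $G$, define $F(b)=f(b\cdot i)(b_{21}i+b_{22})^{-k}$. Thus $F(p(u,Y))=Y^{k/2}f(u+iY)$. Left translation by a lift of an element of $\Gamma$ multiplies $F$ by a constant of modulus one. Hence, for $x\in X$, the function $h\mapsto F(xh)$ on the universal cover is defined up to such a constant, and none of our formulae depends on its choice. The function $F$ and all its left-invariant derivatives are bounded. For $x,y\in X$ set
\[
C_Y(x,y)=\left|\int_0^1F(xp(u,Y))\overline{F(yp(u,Y))}\,du\right|.
\]

\begin{lem}\label{lem:corr}
Let $x,y\in X$, $0<Y,Y'\le1$ and $h\in B(r)$, with $r$ sufficiently small. Then
\begin{align}
F(xhp(u,Y))&=F(xp(h(u),Y))+O(r)\qquad(0\le u\le1),\label{eq:shear}\\
C_Y(xh,yh)&=C_Y(x,y)+O(r),\label{eq:lip}\\
C_{YY'}(x,y)&\le\int_0^1C_{Y'}(xp(u,Y),yp(u,Y))\,du+O(Y).\label{eq:split}
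\end{align}
Moreover, for real $\ell$, the function $\psi_\ell(x)=F(xp(\ell,1))\overline{F(x)}$ on $X$ satisfies
\begin{equation}\label{eq:matrix}
\|\psi_\ell\|_{C^m}\ll(1+|\ell|)^{2m},\qquad\int_X\psi_\ell\ll(1+|\ell|)^{-k}.
\end{equation}
\end{lem}
\begin{proof}
A calculation gives
\[
p(h(u),Y)^{-1}hp(u,Y)=\begin{pmatrix}(h_{21}u+h_{22})^{-1}&0\\h_{21}Y&h_{21}u+h_{22}\end{pmatrix}\in B(O(r)).
\]
This proves \eqref{eq:shear}, and \eqref{eq:lip} follows by the substitution $u\mapsto h(u)$. For bounded $\Phi$ we have $\int_0^1\int_0^1\Phi(u+Yu')\,du'\,du=\int_0^1\Phi+O(Y)$, which gives \eqref{eq:split}.

The first bound in \eqref{eq:matrix} holds because the adjoint action of $p(\ell,1)$ has norm $O((1+|\ell|)^2)$. For the second, multiply $x$ on the right by a rotation and average over all rotations. In the disc model centred at $x$, this averages a holomorphic function over a circle. The mean value property gives the usual formula $|\int_X\psi_\ell|=(1+\ell^2/4)^{-k/2}\int_X|F|^2$ for a vector of lowest weight $k$.
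\end{proof}

\subsection{Galois conjugates of $\Gamma$}
Every element of $\Gamma$ is represented by a matrix over $\mathbb Z[\lambda^2]$ of determinant $1$ or $\lambda^2$. The conjugates of the algebraic integer $\lambda^2$ are the numbers $\lambda_j^2$, where $\lambda_j=2\cos(\pi j/q)$, $1\le j<q/2$ and $(j,q)=1$. Since $q\notin\{3,4,6\}$, some $j>1$ occurs. Conjugating matrix entries gives homomorphisms $\gamma\mapsto\gamma^{(j)}\in G$. These are defined on the group generated by $\Gamma$ and $G_{\mathbb Q}=\mathrm{PGL}_2^+(\mathbb Q)$, and they fix $G_{\mathbb Q}$ pointwise.

We recall the construction of Cohen and Wolfart \cite{CW}. The triangle
\[
\Delta_j=\{z\in\HH:0\le\Re z\le\tfrac12,\ |z|\ge1/\lambda_j\}
\]
has angles $0$, $\pi/2$ and $\pi j/q$. Take the conformal map from $\Delta_1$ to $\Delta_j$ which matches the vertices. By Schwarz reflection it extends to a holomorphic map $\varphi_j:\HH\to\HH$ with
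\begin{equation}\label{eq:embedding}
\varphi_j(\gamma z)=\gamma^{(j)}\varphi_j(z)\qquad(\gamma\in\Gamma).
\end{equation}
If $j>1$, the critical points of $\varphi_j$ are exactly the elliptic points of $\Gamma$ of order $q$.

\begin{lem}\label{lem:sep}
Let $H\ge2$, let $g$ be an integer matrix of positive determinant with entries at most $H$ in modulus, and let $\beta,\gamma\in\Gamma$ have norm at most $H$. If $g^{-1}\beta g\gamma\in B(H^{-A})$, then $g^{-1}\beta g\gamma=1$.
\end{lem}
\begin{proof}
We have $\|\gamma\|^2=2\cosh d(i,\gamma i)$. So \eqref{eq:embedding} and the Schwarz--Pick lemma give $\|\gamma^{(j)}\|\ll\|\gamma\|$ for every $j$, and likewise for $\beta$. Hence $g^{-1}\beta g\gamma$ is represented by a matrix $(m_{ij})$ over $\mathbb Z[\lambda^2]$ whose entries have all their conjugates $O(H^4)$. By hypothesis, $m_{12}$, $m_{21}$ and $m_{11}-m_{22}$ are $O(H^{4-A})$. For large $A$ these algebraic integers have norm less than one in modulus, so they vanish.
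\end{proof}

\begin{lem}\label{lem:rigid}
Let $j>1$. If $g,h\in G$ and $\varphi_j\circ g=h\circ\varphi_j$, then $g\in\Gamma$.
\end{lem}
\begin{proof}
The element $g$ permutes the critical points of $\varphi_j$. The elements of $G$ which permute this infinite discrete set form a discrete group $\Gamma'\supset\Gamma$. This group has a cusp and an elliptic point of order at least $q$. By the Gauss--Bonnet formula its covolume is at least $\pi(1-2/q)$, which is the covolume of $\Gamma$. Thus $\Gamma'=\Gamma$.
\end{proof}

\subsection{Mean values on the critical line}
For large $T$ put
\[
W(t)=T^{-(k-1)/2}e^{(\pi/2-1/T)t}\Lambda(\tfrac12+it).
\]
Stirling's formula gives $|W(t)|\asymp|L(\frac12+it)|$ for $T/2\le t\le4T$. If the $a(n)$ are real, then $W$ is real when $\epsilon=1$ and purely imaginary when $\epsilon=-1$.

\begin{lem}\label{lem:second}
For $h>0$,
\[
\int_{\mathbb R}|W(t)|^2\,dt\ll T\log T,\qquad\int_{\mathbb R}\left|\int_t^{t+h}W(v)\,dv\right|^2dt\ll Th.
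\]
\end{lem}
\begin{proof}
Let $z_v=e^{v+i(\pi-1/T)}/\lambda$ and $\Psi(v)=T^{-(k-1)/2}e^{kv/2}f(z_v)$. Taking the Mellin transform of $f$ along this ray shows that $W(t)$ is a constant of modulus $\asymp1$ times $\int\Psi(v)e^{itv}\,dv$. The points $z_v$ and $-1/(\lambda^2z_v)$ have imaginary parts $\asymp e^v/T$ and $\asymp e^{-v}/T$. Therefore
\[
|\Psi(v)|\asymp T^{1/2}(\Im z_v)^{k/2}|f(z_v)|\ll T^{1/2}\min(1,Te^{-|v|}).
\]
By Plancherel's theorem the two integrals are $\ll\int|\Psi|^2$ and $\ll\int|\Psi(v)|^2\min(h,1/|v|)^2\,dv$. Both bounds follow.
\end{proof}

\begin{lem}\label{lem:twist}
Let $\varpi(t)=6(t-1)(2-t)$. For every positive integer $n$,
\[
\int_T^{2T}L(\tfrac12+it)n^{it}\varpi(t/T)\,dt=T\frac{a(n)}{\sqrt n}+O(n^{5/2}).
\]
\end{lem}
\begin{proof}
Move the integral of $L(s)n^{s-1/2}\varpi((s-\frac12)/(iT))$ to $\Re s=2$. On the horizontal sides $\varpi\ll1/T$, and $L(s)\ll T$ by convexity. On the new vertical side the weight is $\varpi(t/T)+O(1/T)$. Up to $O(n^{3/2})$, the integral is therefore
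\[
n^{3/2}\sum_{m\ge1}\frac{a(m)}{m^2}\int_T^{2T}(n/m)^{it}\varpi(t/T)\,dt.
\]
The inner integral is $T$ if $m=n$, and is $\ll|\log(n/m)|^{-1}\ll n$ otherwise.
\end{proof}

\section{Setup and proof of Theorem~\ref{thm:main}}
For $g\in G_{\mathbb Q}$ write $\Gamma_g=\Gamma\cap g^{-1}\Gamma g$. Let $R$ be a sufficiently large parameter, let $A_1\ge4$ be a sufficiently large constant, and put
\[
M=R^{A_1},\qquad r_1=R/M,\qquad r_2=R^2/M.
\]
The argument rests on three lemmas, whose proofs are given in Section~\ref{sec:lemmas}. The first is the only place where we use that $\Gamma$ is non-arithmetic.

\begin{lem}\label{lem:gap}
There is $c>0$ such that, for every $g\in G_{\mathbb Q}\setminus\Gamma$ and every $\psi\in C_c^\infty(\Gamma_g\backslash\HH)$,
\[
\int_{\Gamma_g\backslash\HH}|\nabla\psi|^2\ge c\int_{\Gamma_g\backslash\HH}|\psi|^2.
\]
\end{lem}

\begin{lem}\label{lem:drift}
There is $c_1>0$ such that $C_{1/M}(yh,y)\ll R^{-c_1}$ whenever $y\in X$, $\hgt(y)\le R$ and $h\in B(3r_2)\setminus B(r_1)$.
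\end{lem}

\begin{lem}\label{lem:spread}
Let $\nu$ be a locally finite Borel measure on $G$ and let $0<Y\le1/2$. For $i=1,2$ put $m_i(u)=\nu\big(p(u,Y)B(r_i)p(u,Y)^{-1}\big)$. Then
\[
m_1(u)\le\nu(B(Y))+R^{-1/4}m_2(u)
\]
for all $u\in[0,1]$ outside a set of measure $O(R^{-1/4}\log(1/Y))$.
\end{lem}

\subsection{Decorrelation of two horocycles}
\begin{prop}\label{prop:decor}
Let $g_1,g_2$ be upper triangular integer matrices of positive determinant, with entries at most $H$ in modulus. If $\Gamma g_1\ne\Gamma g_2$, then for $0<Y\le1$,
\[
C_Y(\Gamma g_1,\Gamma g_2)\ll H^AY^c.
\]
\end{prop}
\begin{proof}
Choose $A_2$ large in terms of $A_1$, and $A_3$ large in terms of $A_2$. Define $R$ by
\[
Y=Y_1Y_2/M,\qquad Y_1=R^{-A_2},\qquad Y_2=R^{-A_3}.
\]
Since $C_Y\ll1$, we may assume that $R$ is large and $H\le R$. It then suffices to prove $C_Y(\Gamma g_1,\Gamma g_2)\ll R^{-c}$. Put $g=g_2g_1^{-1}\notin\Gamma$ and $\tau=M^{-4}$.

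\smallskip\noindent\emph{Step 1: reduction to measures with small, separated atoms.}
Let $\Phi$ be the probability density on $G$ of $b=g_1p(u,Y_1)h$, where $u\in[0,1]$ and $h\in B(1/R)$ are uniform and independent. By \eqref{eq:split} and \eqref{eq:lip},
\begin{equation}\label{eq:thick}
C_Y(\Gamma g_1,\Gamma g_2)\le\int_GC_{Y_2/M}(\Gamma b,\Gamma gb)\Phi(b)\,db+O(1/R).
\end{equation}
We have $\Phi\ll R^3Y_1$. Also $\Phi(b)=0$ unless $b\cdot i\in\DD(g_1i,\varrho)$, where $\varrho=\log(1/Y_1)+O(1)$.

Let $K_r$ be the operator which integrates a function on $\HH$ over discs of radius $r$. Its Selberg transform at the eigenvalue $s(1-s)$, with $1/2\le\Re s\le1$, is $O((1+r)e^{r\Re s})$. By Lemma~\ref{lem:gap}, its norm on $L^2(\Gamma_g\backslash\HH)$ is therefore $O(e^{(1-c)r})$, uniformly in $g$. Now $\mathbf 1_{\DD(g_1i,\varrho)}\ll K_{\varrho+1}\mathbf 1_{\DD(g_1i,1)}$, and the $\Gamma_g$-periodisation of $\mathbf 1_{\DD(g_1i,1)}$ has squared norm $O(\hgt(g_1i))=O(R)$. Hence $\Phi_g(b)=\sum_{\gamma\in\Gamma_g}\Phi(\gamma b)$ satisfies
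\[
\int_{\Gamma_g\backslash G}\Phi_g^2\ll R^7Y_1^{2c}.
\]
As $A_2$ is large, the integral of $\Phi_g$ over $\{\Phi_g>\tau\}$ is $O(1/R)$. For $x=\Gamma b$ define a finitely supported measure on $X$ by
\[
\nu_x=\sum_{\substack{\gamma\in\Gamma_g\backslash\Gamma\\ \Phi_g(\gamma b)\le\tau}}\Phi_g(\gamma b)\,\delta_{\Gamma g\gamma b}.
\]
Then $\int_X\nu_x(X)\,dx\le1$, and unfolding \eqref{eq:thick} gives
\begin{equation}\label{eq:fibres}
C_Y(\Gamma g_1,\Gamma g_2)\le\int_X\int_XC_{Y_2/M}(x,y)\,d\nu_x(y)\,dx+O(1/R).
\end{equation}

Distinct cosets $\Gamma_g\gamma$ give distinct points, so every atom of $\nu_x$ has mass at most $\tau$. Any two atoms can be written as $\Gamma gb$ and $\Gamma g\gamma b$, with $\gamma\in\Gamma$ and with $b,\gamma b$ in the support of $\Phi$. The norms of $b$ and $\gamma$, and the heights of the atoms, are at most $R^{O(A_2)}$. Suppose that $\beta g\gamma b\in gbB(Y_2)$ for some $\beta\in\Gamma$. Then $\|\beta\|\le R^{O(A_2)}$ and $g^{-1}\beta g\gamma\in B(R^{O(A_2)}Y_2)$. Since $A_3$ is large, Lemma~\ref{lem:sep} gives $\beta g\gamma b=gb$. Thus the $\Gamma$-invariant lift $\tilde\nu_x$ of $\nu_x$ to $G$ satisfies
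\begin{equation}\label{eq:atoms}
\tilde\nu_x(\tilde yB(Y_2))\le\tau\qquad\text{for every atom }\tilde y\text{ of }\tilde\nu_x.
\end{equation}

\smallskip\noindent\emph{Step 2: most points are regular.}
Fix $x$ and write $\nu=\nu_x$. Let $x^u$ and $\nu^u$ be the images of $x$ and $\nu$ under right multiplication by $p(u,Y_2)$. By \eqref{eq:split},
\begin{equation}\label{eq:push}
\int C_{Y_2/M}(x,y)\,d\nu(y)\le\int_0^1\int C_{1/M}(x^u,y)\,d\nu^u(y)\,du+O(Y_2\nu(X)).
\end{equation}
Call an atom $y$ of $\nu^u$ \emph{regular} if
\begin{enumerate}
\item[(a)] $\hgt(y)\le R$;
\item[(b)] $\nu^u(yB(r_2))\ge R\tau$;
\item[(c)] $\nu^u(yB(r_1))\le\tau+R^{-1/4}\nu^u(yB(r_2))$.
\end{enumerate}
We bound the mass of the other atoms, on average over $u$. By \eqref{eq:nondiv} and the choice of $A_3$, those failing (a) have mass $O(\nu(X)/R)$.

The set $\{\hgt\le R\}$ is covered by $O(r_2^{-3})$ sets $y'B(r_2/3)$. If one of these contains an atom failing (b), then its mass is less than $R\tau$. So the atoms satisfying (a) but not (b) have mass $O(R\tau r_2^{-3})=O(1/R)$.

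Finally, for each atom $\Gamma\tilde y$ of $\nu$, apply Lemma~\ref{lem:spread} to the left translate of $\tilde\nu_x$ by $\tilde y^{-1}$, with $Y_2$ in place of $Y$. If $y=\Gamma\tilde yp(u,Y_2)$ satisfies (a), then $m_i(u)=\nu^u(yB(r_i))$ by \eqref{eq:inj}. In view of \eqref{eq:atoms}, the atoms satisfying (a) but not (c) have average mass $O(\nu(X)R^{-1/4}\log R)$.

\smallskip\noindent\emph{Step 3: few regular points correlate with $x^u$.}
Fix $u$, and put $\vartheta=R^{-c_2}$ with $c_2=\min(c_1/3,1/12)$. Let $E$ be the set of regular atoms $y$ with $C_{1/M}(x^u,y)\ge\vartheta$. Call $y,y'$ \emph{$r$-separated} if $y'\notin yB(r)$. Choose a maximal $r_2$-separated subset $\{y_i\}$ of $E$. The sets $y_iB(r_2)$ cover $E$, and by volume comparison the sets $y_iB(3r_2)$ have bounded overlap.

Let $y_{i,1},\dots,y_{i,J}$ be a maximal $r_1$-separated subset of $E\cap y_iB(r_2)$. Any two of these points differ by an element of $B(3r_2)\setminus B(r_1)$. The Cauchy--Schwarz inequality in $L^2[0,1]$ and Lemma~\ref{lem:drift} give
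\[
(J\vartheta)^2\ll\sum_{l,l'\le J}C_{1/M}(y_{i,l},y_{i,l'})\ll J+J^2R^{-c_1}.
\]
Hence $J\ll\vartheta^{-2}$. By (b) and (c),
\[
\nu^u(E\cap y_iB(r_2))\le\sum_{l\le J}\nu^u(y_{i,l}B(r_1))\ll\vartheta^{-2}R^{-1/4}\nu^u(y_iB(3r_2)).
\]
Summing over $i$ gives $\nu^u(E)\ll\vartheta\nu(X)$. Together with Step 2, this shows that \eqref{eq:push} is $O(\vartheta\nu(X)+1/R)$. Substitution in \eqref{eq:fibres} completes the proof.
\end{proof}

\subsection{Orthogonality of dilates}
Put $w(t)=t^ke^{-4\pi t}$ and $c_f=\int_X|F|^2>0$.

\begin{prop}\label{prop:orth}
For positive integers $m,m'$ and real $\xi\ge1$,
\[
S(m,m';\xi):=\sum_{n\ge1}\frac{a(mn)\overline{a(m'n)}}{n}\,w\Big(\frac n\xi\Big)=c_f\mathbf 1_{m=m'}+O\big((mm')^A\xi^{-c}\big).
\]
\end{prop}
\begin{proof}
Let $Y=1/\xi$ and $g_{b,m}(z)=(z+b)/m$ for $0\le b<m$. Then
\[
m^{-1/2}\sum_bF(g_{b,m}p(u,Y))=Y^{k/2}\sum_{n\ge1}a(mn)n^{(k-1)/2}e^{2\pi in(u+iY)}.
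\]
By Parseval's identity,
\[
S(m,m';\xi)=\frac1{\sqrt{mm'}}\sum_{b,b'}\int_0^1F(g_{b,m}p(u,Y))\overline{F(g_{b',m'}p(u,Y))}\,du.
\]
The only affine maps in $\Gamma$ are the integer translations. So $\Gamma g_{b,m}=\Gamma g_{b',m'}$ only if $m=m'$ and $b=b'$. In that case the integral is $c_f+O(m^AY^c)$ by Lemma~\ref{lem:equi}. Proposition~\ref{prop:decor} bounds all the other terms.
\end{proof}

For large $x$ put $\Omega(n)=\int_x^{x^2}w(n/\xi)\,d\xi/\xi$. Then $0\le\Omega(n)\ll1$, and $\Omega(n)\ll e^{-n/x^2}$ for $n>x^3$. The terms with $n>x^3$ are therefore negligible in all the sums below. Proposition~\ref{prop:orth} shows that there is $\eta_0>0$ such that
\begin{equation}\label{eq:typeI}
\sum_{d\mid r}\frac{a(mr)\overline{a(m'r)}}r\,\Omega(r)=\mathbf 1_{m=m'}\frac{c_f\log x}{d}+O(x^{-\eta_0})\qquad(m,m',d\le x^{\eta_0}),
\end{equation}
where the sum is over the positive multiples $r$ of $d$.

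From now on $\omega$ is a completely multiplicative function whose values $\omega(p)$ are independent and uniform on the unit circle. The random variables $\omega(n)$ are orthonormal.

\subsection{Proof of Theorem~\ref{thm:first}}
\begin{proof}
Let $x=T^{1/40}$ and $y=x^{1/U}$, where $U$ is a large constant. Call $r$ \emph{rough} if it has no prime factor $p\le y$. By the fundamental lemma of the sieve \cite[Lemma~6.3]{IK}, there are an absolute constant $s_0$ and weights $|\mu_d^\pm|\le1$, supported on $d\le y^{s_0}$, such that
\[
\sum_{d\mid r}\mu_d^-\le\mathbf 1_{r\text{ rough}}\le\sum_{d\mid r}\mu_d^+,\qquad\sum_d\frac{\mu_d^\pm}d\asymp\frac1{\log y}.
\]
Take $U>(s_0+1)/\eta_0$, and define
\[
D(t)=\sum_{m\le y}\ \sum_{\substack{r\le x^3\\r\text{ rough}}}\frac{a(mr)\Omega(r)}{(mr)^{1/2+it}}.
\]
An integer has at most one factorisation $mr$ of this kind. So $D$ has length at most $x^4$, and its coefficients are bounded by \eqref{eq:hecke}. Lemma~\ref{lem:twist} gives
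\[
\int_T^{2T}L(\tfrac12+it)\overline{D(t)}\varpi(t/T)\,dt=T\sum_{m\le y}\ \sum_{\substack{r\le x^3\\r\text{ rough}}}\frac{|a(mr)|^2\Omega(r)}{mr}+O(x^{14}).
\]
By the lower bound sieve and \eqref{eq:typeI}, the double sum is $\gg\sum_{m\le y}\log x/(m\log y)\gg\log x$. Therefore
\begin{equation}\label{eq:lower}
\int_T^{2T}|L(\tfrac12+it)D(t)|\,dt\gg T\log T.
\end{equation}

We next bound the fourth moment of $D$. Put
\[
G_r=\sum_{m\le y}\frac{a(mr)\omega(m)}{\sqrt m},\qquad b_r=\frac{\Omega(r)G_r}{\sqrt r}.
\]
Since $D^2$ has length at most $T$, the mean value theorem for Dirichlet polynomials gives
\[
\int_T^{2T}|D(t)|^4\,dt\ll T\,\EE\Big|\sum_rb_r\omega(r)\Big|^4,
\]
where $r$ runs over the rough integers up to $x^3$. Condition on $(\omega(p))_{p\le y}$, which fixes the $b_r$. A rough integer $n\le x^6$ has at most $2^{6U}$ divisors. The conditional expectation is therefore
\[
\sum_n\Big|\sum_{rr'=n}b_rb_{r'}\Big|^2\le2^{6U}\Big(\sum_r|b_r|^2\Big)^2.
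\]
By the upper bound sieve and \eqref{eq:typeI}, for every choice of $(\omega(p))_{p\le y}$,
\begin{align*}
\sum_r|b_r|^2&\ll\sum_{m,m'\le y}\frac{\omega(m)\overline{\omega(m')}}{\sqrt{mm'}}\sum_d\mu_d^+\sum_{d\mid r}\frac{a(mr)\overline{a(m'r)}}r\,\Omega(r)\\
&=c_f\log x\sum_{m\le y}\frac1m\sum_d\frac{\mu_d^+}d+O(y^{s_0+1}x^{-\eta_0})\ll\log x.
\end{align*}
Hence $\int_T^{2T}|D|^4\ll T(\log T)^2$. By \eqref{eq:lower}, H\"older's inequality and Lemma~\ref{lem:second},
\[
T\log T\ll\left(\int_T^{2T}|L(\tfrac12+it)|\,dt\right)^{1/2}(T\log T)^{1/4}\big(T(\log T)^2\big)^{1/4}.
\]
This proves the theorem.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\begin{proof}
Let $h=K/\log T$, where $K$ is a large constant. For $T-h\le t\le2T$ put
\[
I(t)=\int_t^{t+h}W(v)\,dv,\qquad J(t)=\int_t^{t+h}|W(v)|\,dv.
\]
Integrating over this range, Theorem~\ref{thm:first} and Lemma~\ref{lem:second} give
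\[
\int J\gg hT\sqrt{\log T},\qquad\int|I|\ll T\sqrt h=\frac{hT\sqrt{\log T}}{\sqrt K},\qquad\int J^2\ll h^2T\log T.
\]
Let $\mathcal S$ be the set where $J(t)>|I(t)|$. If $K$ is large enough, then $\int_{\mathcal S}J\ge\int J-\int|I|\gg hT\sqrt{\log T}$. By the Cauchy--Schwarz inequality, $\meas\mathcal S\gg T$.

One of $W$ and $iW$ is real, and it changes sign in $(t,t+h)$ for each $t\in\mathcal S$. A given sign change accounts for a set of $t$ of measure at most $h$. Thus $N_0(3T)\gg T/h\gg T\log T$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:off}}
\begin{proof}
By \eqref{eq:hecke} and the Rademacher--Menshov theorem, $L(s,\omega)=\sum a(n)\omega(n)n^{-s}$ almost surely converges in $\Re s>1/2$. Moreover $\EE|L(\sigma,\omega)|^2\ll(\sigma-1/2)^{-1}$ for $1/2<\sigma\le1$.

If $t$ is uniform in $[T,2T]$, then $L(\cdot+it)$ converges in distribution to $L(\cdot,\omega)$ in the space of holomorphic functions on $\Re s>1/2$. We recall the argument, which is Bagchi's \cite{Bagchi}. For $1/2<\Re s<3/2$,
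\[
L(s)=\sum_n\frac{a(n)}{n^s}e^{-n/\sqrt T}-\frac1{2\pi i}\int_{\Re(s+v)=1/2}L(s+v)\Gamma(v)T^{v/2}\,dv.
\]
After replacing $s$ by $s+it$, the integral tends to zero in mean by Lemma~\ref{lem:second}, locally uniformly in $s$. By the mean value theorem, the sum is approximated arbitrarily well in mean square by a fixed partial sum of $L$. The Kronecker--Weyl theorem applies to that partial sum. For $\Re s>1$ one uses absolute convergence instead.

By Hurwitz's theorem, the functions which are not identically zero and vanish somewhere in a given open disc form an open set. Suppose that $L(\cdot,\omega)$ has a zero with positive probability. Then there is a disc, with closure in $\Re s>1/2$, in which $L(\cdot+it)$ has a zero for a set of $t\in[T,2T]$ of measure $\gg T$. This gives the theorem. We may therefore assume that $L(\cdot,\omega)$ almost surely has no zero, and seek a contradiction.

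\smallskip\noindent\emph{Extracting a root.}
Fix a small $\eta>0$ and an integer $\ell\ge6/\eta$. Let $n_0$ be least with $a(n_0)\ne0$, and set
\[
\Theta(s)=\left(\frac{L(s,\omega)}{a(n_0)\omega(n_0)n_0^{-s}}\right)^{1/\ell},\qquad\Theta(+\infty)=1.
\]
This is a holomorphic function on $\Re s>1/2$ with values in $L^{2\ell}$. For large $\Re s$ it is given by the binomial series. Two facts follow there, and they persist by analytic continuation. First,
\[
\Theta(s)=\sum_{(r,n_0)=1}\theta_r(s)\omega(r),
\]
where $r$ runs over positive integers and $\theta_r(s)$ depends only on $(\omega(p))_{p\mid n_0}$. Second, if $y\ge n_0$ and $\EE_y$ is conditional expectation given $(\omega(p))_{p\le y}$, then $(\EE_y\Theta)^\ell=\EE_y(\Theta^\ell)$.

Let $x$ be large, $\sigma=1/2+1/\log x$, $y=(\log x)^{10}$ and $\Theta=\Theta(\sigma)$. Let $\Theta_0,\Theta_1,\Theta_2$ be the parts of the series with $r\le y$, with $y<r\le x^\eta$ and with $x^\eta<r\le x^3$. Partial sum operators are uniformly bounded on $L^{2\ell}$, by the M.~Riesz theorem for compact groups with ordered dual \cite[Theorem~8.7.2]{Rudin}. Since $\Theta_0$ is also a partial sum of $\EE_y\Theta$, we obtain
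\begin{equation}\label{eq:norms}
\|\Theta_i\|_{2\ell}^{2\ell}\ll\log x\quad(i=0,1,2),\qquad\|\Theta_0\|_{2\ell}^{2\ell}\ll\sum_{n\ y\text{-smooth}}\frac{|a(n)|^2}n\ll(\log y)^2.
\end{equation}
To justify the last bound, let $Z\ge y^{1/\eta}$. A $y$-smooth $n\in(Z,2Z]$ has a $y$-smooth divisor $d\in(Z^\eta,Z^{2\eta}]$. For such $d$, Proposition~\ref{prop:orth} gives $S(d,d;Z/d)\ll1$, as $\eta$ is small. By Rankin's trick, this range of $n$ contributes
\[
\ll\sum_{\substack{d>Z^\eta\\d\ y\text{-smooth}}}\frac1d\ll Z^{-\eta/\log y}\log y.
\]
Sum this over dyadic $Z$, and use \eqref{eq:hecke} for $n\le y^{1/\eta}$.

\smallskip\noindent\emph{A correlation estimated in two ways.}
Put $\Omega_1(n)=\int_x^{x^2}w(n/\xi)^{1/2}\,d\xi/\xi$, so that $\Omega\ll\Omega_1\ll1$, and let
\[
\Psi=\sum_{\substack{n\le x^3\\(n,n_0)=1}}\frac{a(n)\omega(n)}{\sqrt n}\,\Omega_1(n).
\]
Then $\|\Psi\|_2^2\ll\log x$. By \eqref{eq:typeI} and M\"obius inversion,
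\begin{equation}\label{eq:big}
\EE\big(L(\sigma,\omega)\overline\Psi\big)\gg\log x.
\end{equation}
In this expectation we may replace $L(\sigma,\omega)$ by $a(n_0)\omega(n_0)n_0^{-\sigma}(\Theta_0+\Theta_1+\Theta_2)^\ell$, because the difference involves only terms with $r>x^3$. Expand the power. A term with more than $3/\eta$ factors $\Theta_2$ is orthogonal to $\Psi$. By \eqref{eq:norms} and H\"older's inequality, the terms without a factor $\Theta_1$ therefore contribute
\[
\ll(\log x)^{3/(2\ell\eta)}(\log y)(\log x)^{1/2}\ll(\log x)^{3/4}\log\log x.
\]

Each remaining term has the form $\Theta_1\Xi$, with $\|\Theta_1\|_2\|\Xi\|_2\ll\log x$. Fix $(\omega(p))_{p\mid n_0}$ and write $\Theta_1=\sum\alpha_m\omega(m)$ and $\Xi=\sum\beta_r\omega(r)$. Here $y<m\le x^\eta$. We have
\[
w\Big(\frac{mr}\xi\Big)^{1/2}w\Big(\frac{m'r}\xi\Big)^{1/2}=\Big(\frac{2\sqrt{mm'}}{m+m'}\Big)^kw\Big(\frac{(m+m')r}{2\xi}\Big).
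\]
So for $x\le\xi\le x^2$, the Cauchy--Schwarz inequality in $r$ and Proposition~\ref{prop:orth} give
\begin{align*}
\bigg|\sum_{m,r}\alpha_m\beta_r\frac{\overline{a(mr)}}{\sqrt{mr}}w\Big(\frac{mr}\xi\Big)^{1/2}\bigg|^2
&\le\|\beta\|_2^2\sum_{m,m'}\frac{|\alpha_m\alpha_{m'}|}{\sqrt{mm'}}\Big|S\Big(m,m';\frac{2\xi}{m+m'}\Big)\Big|\\
&\ll y^{-1}\|\alpha\|_2^2\|\beta\|_2^2.
\end{align*}
Integrate over $\xi$, discard the negligible terms with $mr>x^3$, and average over $(\omega(p))_{p\mid n_0}$. We find that $\EE(\Theta_1\Xi\overline\Psi)\ll y^{-1/2}(\log x)^2=o(1)$. The left side of \eqref{eq:big} is thus $o(\log x)$, which is the required contradiction.
\end{proof}

\section{Proofs of the main lemmas}\label{sec:lemmas}

\subsection{Proof of Lemma~\ref{lem:gap}}
\begin{proof}
We may take $\psi$ real. Norms and unlabelled integrals are over $\Gamma_g\backslash\HH$, and all constants are independent of $g$. Fix $j>1$, and write $\varphi=\varphi_j$ and $\gamma^*=\gamma^{(j)}$.

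\smallskip\noindent\emph{Step 1: a subharmonic function.}
Put $\phi_1=g\circ\varphi$ and $\phi_2=\varphi\circ g$. Let $\gamma\in\Gamma_g$. Since $g$ is rational, $(g\gamma g^{-1})^*=g\gamma^*g^{-1}$. By \eqref{eq:embedding}, both maps satisfy $\phi_i(\gamma z)=g\gamma^*g^{-1}\phi_i(z)$. Hence $\delta(z)=d(\phi_1(z),\phi_2(z))$ is $\Gamma_g$-invariant, and so is the smooth function
\[
U=\log\cosh^2\frac\delta2=\log\frac{|\phi_1-\overline{\phi_2}|^2}{4\,\Im\phi_1\,\Im\phi_2}.
\]
Let $e_i(z)=|\phi_i'(z)|\Im z/\Im\phi_i(z)$, which is at most $1$, and put
\[
V=(e_1^2+e_2^2)\tanh^2(\delta/2)\le2.
\]
For the hyperbolic Laplacian $\Delta=4(\Im z)^2\partial\bar\partial$ we compute
\[
\Delta U=e_1^2+e_2^2+8(\Im z)^2\,\Re\frac{\phi_1'\overline{\phi_2'}}{(\phi_1-\overline{\phi_2})^2}\ge e_1^2+e_2^2-\frac{2e_1e_2}{\cosh^2(\delta/2)}\ge V.
\]
Also $|\nabla U|\le(e_1+e_2)\tanh(\delta/2)\le\sqrt{2V}$. Integration by parts gives
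\[
\int V\psi^2\le-2\int\psi\,\nabla\psi\cdot\nabla U\le2\sqrt2\Big(\int V\psi^2\Big)^{1/2}\|\nabla\psi\|.
\]
Therefore
\begin{equation}\label{eq:hardy}
\int V\psi^2\le8\|\nabla\psi\|^2.
\end{equation}

\smallskip\noindent\emph{Step 2: regions with cyclic stabilisers.}
For $z=b\cdot i$ define
\[
\rho(z)=\min_{\beta\in\Gamma}\min_{\pm}\|b^{-1}\beta gb\pm I\|.
\]
This does not depend on the choice of $b$, and it is positive because $g\notin\Gamma$. It is $\Gamma_g$-invariant, and $\log\rho$ is $1$-Lipschitz. The functions
\[
L_1(z)=\log\hgt(z),\qquad L_2(z)=\log\hgt(gz),\qquad L_3(z)=\log\frac{c_0}{\rho(z)\hgt(z)}
\]
are thus $\Gamma_g$-invariant and $2$-Lipschitz.

We claim that each set $\{L_i>0\}\subset\HH$ is a disjoint union of open sets which $\Gamma_g$ permutes with cyclic stabilisers. For $i=1,2$ these sets are horoballs. For $i=3$, take the nonempty sets
\[
O_\beta=\{b\cdot i:\min_\pm\|b^{-1}\beta gb\pm I\|<c_0/\hgt(\Gamma b)\}\qquad(\beta\in\Gamma).
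\]
They are disjoint by \eqref{eq:inj}. For $\gamma\in\Gamma_g$ we have $\gamma O_\beta=O_{\beta'}$, where $\beta'g=\gamma\beta g\gamma^{-1}$. So the stabiliser of $O_\beta$ centralises the nontrivial element $\beta g$. It is therefore a discrete subgroup of a one-parameter group, which proves the claim.

The quotient of $\HH$ by a cyclic discrete group has bottom of spectrum $1/4$. Put $\chi_i=\min(1,\max(0,(L_i-1)/100))$. Then $\chi_i\psi$ is supported in $\{L_i\ge1\}$, and so
\[
\|\chi_i\psi\|\le2\|\nabla(\chi_i\psi)\|\le2\|\nabla\psi\|+\|\psi\|/25.
\]
Outside $\mathcal G=\{L_1,L_2,L_3\le101\}$ some $\chi_i$ equals $1$. Hence
\begin{equation}\label{eq:thin}
\|\psi\|\ll\|\psi\mathbf 1_{\mathcal G}\|+\|\nabla\psi\|.
\end{equation}

\smallskip\noindent\emph{Step 3: the remaining region.}
Let $\mathcal G'=\{L_1,L_2,L_3\le103\}$, which contains the $1$-neighbourhood of $\mathcal G$. We claim that
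\begin{equation}\label{eq:positive}
\int_{\DD(z,1)}V\gg1\qquad(z\in\mathcal G').
\end{equation}
Given $z\in\mathcal G'$, choose $\beta,\gamma\in\Gamma$ such that $z'=\gamma^{-1}z$ and $\beta gz$ lie in a fixed compact set. Then $g'=\beta g\gamma$ lies in a fixed compact subset of $G$. Since $\rho(z)\gg1$, it is bounded away from $\Gamma$. Put $h=\beta^*g\gamma^*$. The function $e_1(\zeta)=|\varphi'(\zeta)|\Im\zeta/\Im\varphi(\zeta)$ is $\Gamma$-invariant, is independent of $g$, and has isolated zeros. Thus the integral in \eqref{eq:positive} is at least
\[
\int_{\zeta\in\DD(z',1)}e_1(\zeta)^2\tanh^2\Big(\tfrac12d\big(h\varphi(\zeta),\varphi(g'\zeta)\big)\Big).
\]
Suppose that this tends to zero along a sequence of pairs $(g,z)$. After passing to a subsequence, $z'$ converges and $g'\to g_\infty\notin\Gamma$. If $h$ tended to infinity, the factor $\tanh^2$ would tend to $1$ uniformly, which is impossible. So we may also assume that $h\to h_\infty$. Then $h_\infty\circ\varphi=\varphi\circ g_\infty$ on a disc, and hence on $\HH$. This contradicts Lemma~\ref{lem:rigid} and proves \eqref{eq:positive}.

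By \eqref{eq:positive}, the bound $V\le2$ and Poincar\'e's inequality on a unit disc,
\[
\int_{\DD(z,1)}\psi^2\ll\int_{\DD(z,1)}\big(V\psi^2+|\nabla\psi|^2\big)\qquad(z\in\mathcal G').
\]
Integrating over $z\in\Gamma_g\backslash\mathcal G'$ gives $\|\psi\mathbf 1_{\mathcal G}\|^2\ll\int V\psi^2+\|\nabla\psi\|^2$. The lemma now follows from \eqref{eq:hardy} and \eqref{eq:thin}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:drift}}
\begin{proof}
Put $\ell(u)=M(h(u)-u)$. On $[0,1]$ we have $\ell(u),\ell'(u)\ll R^2$. Since $p(h(u),1/M)=p(u,1/M)p(\ell(u),1)$, formula \eqref{eq:shear} gives
\[
C_{1/M}(yh,y)=\left|\int_0^1\psi_{\ell(u)}\big(yp(u,1/M)\big)\,du\right|+O(r_2).
\]
Divide $[0,1]$ into $J=\lceil R^3\rceil$ equal intervals, with left endpoints $u_i$. On each of them we may replace $\ell(u)$ by $\ell_i=\ell(u_i)$, at a cost of $O(1/R)$. The average over the $i$th interval is then
\[
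\int_0^1\psi_{\ell_i}\big(y_ip(u,J/M)\big)\,du,\qquad y_i=yp(u_i,1/J),\qquad\hgt(y_i)\ll R^4.
\]
By Lemma~\ref{lem:equi} and \eqref{eq:matrix}, this is $O((1+|\ell_i|)^{-k}+R^AM^{-c})$, where $A$ and $c$ do not depend on $A_1$. For large $A_1$ we obtain
\[
C_{1/M}(yh,y)\ll\frac1R+\int_0^1(1+|\ell(u)|)^{-k}\,du.
\]
Now $|\ell(u)|\asymp M|Q_h(u)|$, and $\sup_{[0,1]}M|Q_h|\gg Mr_1=R$ by \eqref{eq:Q}. By \eqref{eq:remez}, the set where $|\ell(u)|\le R^{1/2}$ has measure $O(R^{-1/8})$. The lemma follows with $c_1=\min(1/8,k/2)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:spread}}
\begin{proof}
An element $h$ counted by $m_1(u)$ or $m_2(u)$ has trace close to $\pm2$. Choose its representative with positive trace, and put
\[
P_h(u)=\|p(u,Y)^{-1}(h-I)p(u,Y)\|^2.
\]
This is a polynomial of degree at most four, and $m_i(u)=\nu\{h:P_h(u)\le r_i^2\}$. The upper right entry of the matrix inside the norm is $Q_h(u)/Y$. If $P_h\le r_2^2$ on all of $[0,1)$, then \eqref{eq:Q} gives $\|h-I\|\ll Yr_2$, so $h\in B(Y)$. These $h$ contribute at most $\nu(B(Y))$ to $m_1(u)$.

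For every other $h$, let $\mathcal I_h$ be the family of maximal dyadic subintervals of $[0,1)$ on which $P_h\le r_2^2$. If $I\in\mathcal I_h$, then $P_h$ exceeds $r_2^2$ somewhere on the parent of $I$. So \eqref{eq:remez} gives
\begin{equation}\label{eq:tight}
\meas\{u\in I:P_h(u)\le r_1^2\}\ll R^{-1/2}|I|.
\end{equation}
If $|u'-u|\le Y$, then $p(u,Y)^{-1}p(u',Y)$ is bounded, and hence $P_h(u')\ll P_h(u)$. As $R$ is large, every $u\in[0,1)$ with $P_h(u)\le r_1^2$ therefore lies in an interval of $\mathcal I_h$ of length at least $Y/2$.

For a dyadic interval $I$, let $\nu_I$ be the restriction of $\nu$ to the bounded set $\{h:I\in\mathcal I_h\}$. Put $m_I(u)=\nu_I\{h:P_h(u)\le r_1^2\}$. For fixed $u$, the sets $\{h:I\in\mathcal I_h\}$ with $I\ni u$ are disjoint. Consequently
\[
m_1(u)\le\nu(B(Y))+\sum_{\substack{I\ni u\\|I|\ge Y/2}}m_I(u),\qquad m_2(u)\ge\sum_{I\ni u}\nu_I(G).
\]
The inequality of the lemma thus holds unless $m_I(u)>R^{-1/4}\nu_I(G)$ for some $I\ni u$ with $|I|\ge Y/2$. By \eqref{eq:tight} and Markov's inequality, this happens on a subset of $I$ of measure $O(R^{-1/4}|I|)$. There are $O(\log(1/Y))$ possible lengths of $I$, and summing over these intervals proves the lemma.
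\end{proof}

\end{document}
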